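\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fC}{\mathfrak C}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TL}{\mathrm{TL}^{\mathrm{ev}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
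\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\begin{center}
{\LARGE\bf Simple Compact Quantum Groups without Property (T)\\[1mm] are Classical or Free in Large Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We classify the compact quantum groups without proper quotients that fail property (T), provided that their non-trivial irreducible representations have dimension above an absolute constant. They are the quantum automorphism groups of finite dimensional C$^*$-algebras and, up to monoidal equivalence, the classical simple Lie groups. Nothing is assumed about fusion rules or intertwiner spaces. More generally, every non-trivial rigid C$^*$-tensor category whose non-trivial simple objects are large has a non-trivial subcategory that has property (T), is Temperley--Lieb, or is symmetric. The proof combines harmonic cocycles on tensor categories with a stability theorem for Q-systems.
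\end{abstract}

\section*{Introduction}

In 2009, Banica and Speicher \cite{BS} singled out the easy quantum groups, whose intertwiners are spanned by partitions. The basic examples are of two kinds: classical groups, and their free versions, which are governed by noncrossing partitions. Raum and Weber \cite{RW1} found uncountably many further examples by encoding varieties of groups in categories of partitions, and they later completed the classification in the orthogonal case \cite{RW2}. The examples of \cite{RW1} are composite, since each has the symmetric group as a proper quotient. So the underlying question remains: \emph{if no combinatorial structure is assumed, are there building blocks other than the classical and the free ones?}

We call a non-trivial compact quantum group \emph{simple} if it has no proper non-trivial quotient, that is, if each non-trivial irreducible representation is faithful. In Wang's terminology, it is absolutely simple with property F. The classification of these quantum groups belongs to his programme for a quantum Killing--Cartan theory; see \cite[Problem 3.8(1)]{Wa2} and \cite[Problem 5.2(b)]{Wa3}. The standard examples are the finite simple groups, the adjoint simple Lie groups with their twists and $q$-deformations, and the quantum automorphism groups $\Aut^+(B,\psi)$ of finite dimensional C$^*$-algebras with a $\delta$-form \cite{Wa1,Ba}. The last family contains the quantum permutation groups $S_m^+$.

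Some of these are rigid: the representation categories of finite groups and of $PSU_q(2m+1)$, $0<q<1$, have property (T) \cite{Ar,PV}. We show that, in large dimension, the non-rigid part of the list is complete.

\begin{thmstar}[See Theorem \ref{thm:simple}]\label{A}
There is a constant $N_0$ with the following property. Let $G$ be a simple compact quantum group whose non-trivial irreducible representations have quantum dimension at least $N_0$. Then exactly one of the following holds.
\begin{enumerate}
\item $\Rep G$ has property (T).
\item $G\cong\Aut^+(B,\psi)$ for a finite dimensional C$^*$-algebra $B$ with a $\delta$-form $\psi$.
\item $G$ is monoidally equivalent to $PU_m$, $PSO_m$ or $PSp_m$ for some $m$.
\end{enumerate}
\end{thmstar}

In cases 2 and 3 the intertwiners are described by noncrossing partitions, or by pair partitions and determinants. Thus the combinatorics that is postulated in the theory of easy quantum groups appears here as a conclusion. In the Kac case, the hypotheses can be checked on a classical subgroup, or on a diagonal subgroup as considered in \cite{RW1}.

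\begin{thmstar}[See Corollary \ref{cor:kac}]
Let $G$ be a simple compact quantum group of Kac type. Assume that $G$ contains a compact Lie group of dimension at least $N_0^2$, or the dual of a discrete group without property (T) that needs at least $N_0$ generators. Then $G$ is monoidally equivalent to $S_m^+$, $PU_m$, $PSO_m$ or $PSp_m$.
\end{thmstar}

Both results follow from a statement that needs neither simplicity nor a fibre functor. Its hypothesis is the analogue of Gowers' quasirandomness for finite groups \cite{Go}.

\begin{thmstar}[See Theorem \ref{thm:trichotomy}]
Let $\cC$ be a non-trivial rigid C$^*$-tensor category whose non-trivial simple objects have dimension at least $N_0$. Then $\cC$ has a non-trivial full tensor subcategory that has property (T), is the even part of a Temperley--Lieb category, or is the representation category of a compact group.
\end{thmstar}

The closest earlier recognition theorems start from much more information. They prescribe the fusion rules \cite{KW,Mr}, or they prescribe a generating morphism and bound the first intertwiner spaces \cite{BJ,MPS}. For ordinary groups, Larsen's alternative \cite{Ka} recognises the classical groups from a small fourth moment. In our setting there is no given generator and no bound on any intertwiner space.

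The method has three parts. In Section \ref{sec:cocycles}, the failure of property (T) produces a harmonic cocycle, as it does for groups by work of Mok, Korevaar--Schoen and Shalom \cite{Sh}. The cocycle turns each intertwiner into a closed polygon in a Hilbert space, and we apply to it the quadrilateral identity behind Enflo's notion of roundness \cite{En}. Our use of covariance operators follows Ozawa \cite{Oz}. The cohomology of tensor categories was developed in \cite{PSV}.

In Section \ref{sec:expanding} we attach to a simple object $V$ a number $\eps(V)$, which measures how nearly morphisms acting on $V$ from the left can commute with morphisms acting from the right. If $\eps(V)$ is small, a single intertwiner outside Temperley--Lieb forces the cocycle to have an almost invariant finite dimensional part. A Bochner-type argument makes this part exactly invariant, and then the category is symmetric.

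In Sections \ref{sec:stability} and \ref{sec:minimal} we produce an object with small $\eps$. We start from an object $V$ of nearly minimal dimension. If $\eps(V)$ is not small, then $V\ot\bar V$ contains an approximate algebra of dimension $O(d(V))$. This step is modelled on the stabiliser theorem for approximate groups \cite{Hr}. We correct the approximate algebra to a Q-system, whose square root is the desired object. Correcting an almost associative product by a cohomological argument is an old idea \cite{Jo}; see \cite{Ki} for a dimension-free result on C$^*$-algebras.

We do not compute $N_0$. Theorem \ref{A} leaves open both the quantum groups with property (T) and those with a small representation.

\section{Preliminaries and notations}

\subsection{Compact quantum groups and tensor categories}

A \emph{tensor category} is a strict rigid C$^*$-tensor category with simple unit $\one$, closed under finite direct sums and subobjects. Subcategories are full and closed under all these operations. By Tannaka--Krein duality \cite{Wo}, quotients of a compact quantum group $G$ correspond to subcategories of $\Rep G$. By the Doplicher--Roberts theorem \cite{DR}, a tensor category with a unitary symmetric braiding is monoidally equivalent to $\Rep K$ for a compact group $K$. We call such a category \emph{symmetric}.

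We also use rigid C$^*$-2-categories with simple units, and we call their 1-morphisms objects. We write $\alpha\beta$ for $\alpha\ot\beta$. Duals are taken with standard solutions of the conjugate equations \cite{LR}. They define the dimension $d$, the trace $\Tr$ with $\Tr(1_\alpha)=d(\alpha)$, the normalised trace $\tr$, and the partial traces. We put $\langle f,g\rangle=\Tr(g^*f)$ and $\|f\|_2^2=\langle f,f\rangle$, while $\|f\|$ is the operator norm. Moving a leg of a morphism between source and target by Frobenius reciprocity is called \emph{bending}. It preserves $\|\cdot\|_2$.

Two elementary estimates will be used often. If every simple summand of the range of $f$ has dimension at least $D$, then
\begin{equation}\label{eq:op}
\|f\|^2\le \|f\|_2^2/D .
\end{equation}
If $a,b$ are self-adjoint and $\varphi$ is $L$-Lipschitz, then expansion in the spectral projections of $a$ and $b$ gives
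\begin{equation}\label{eq:lip}
\|\varphi(a)x-x\varphi(b)\|_2\le L\,\|ax-xb\|_2 .
\end{equation}

\subsection{Generators and Q-systems}

A \emph{generator} is a simple object $V$ of a 2-category with $\delta=d(V)>1$. The subobjects of direct sums of alternating words in $V$ and $\bar V$ form a 2-category $\fC(V)$ with two 0-cells: $0$ on the left of $V$ and $1$ on its right. Its part at $0$ is the tensor category $\cC(V)$ generated by $V\bar V$. The symbol $V^\pm$ denotes whichever of $V$ and $\bar V$ fits the context.

Every non-invertible simple object of a tensor category is a generator. A second source of generators are the Q-systems, which for us are C$^*$-Frobenius algebras $Q$ with $\dim\Hom(\one,Q)=1$. Every Q-system is of the form $V\bar V$ with $V$ simple \cite{Mu}. A sub-Q-system is a subobject that contains $\one$ and is closed under multiplication and duality. The sub-Q-systems of $V\bar V$ correspond to factorisations $V\cong V_1V_2$, and hence, with the order reversed, to the sub-Q-systems of $\bar VV$ \cite{Bi}.

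Put $P=\End(V\bar V)$ and $P'=\End(\bar VV)$. Let $e\in P$ and $e'\in P'$ be the central projections onto $\one$, and put $\tau=\Tr/\delta$. Let $\mu:(V\bar V)^2\to V\bar V$ be the cap on the two middle letters. The \emph{convolution} $x*y=\mu(x\ot y)\mu^*$ of positive elements of $P$ is positive. Rotation by one leg gives the \emph{Fourier transform} $x\mapsto\hat x\in P'$, and rotation by two legs gives an anti-automorphism $x\mapsto\bar x$ of $P$. With the appropriate direction of rotation we have (see \cite{JLW})
\begin{equation}\label{eq:fourier}
\widehat{x*y}=\hat x\hat y,\qquad \widehat{\bar x^*}=\hat x^*,\qquad \hat xe'=\tau(x)e',\qquad 1*y=\tau(y)1,\qquad \tau(x*y)=\tau(x)\tau(y).
\end{equation}

For $\delta\ge2$, let $f_k$ be the Jones--Wenzl subobject of an alternating word of length $k$. There is one for each choice of the first letter. We have $f_kV^\pm\cong f_{k-1}\oplus f_{k+1}$, and $d_k:=d(f_k)$ is the value at $\delta$ of the Chebyshev polynomial $\prod_{i=1}^k\bigl(t-2\cos\frac{\pi i}{k+1}\bigr)$. We call $V$ \emph{free} if all morphisms between alternating words are linear combinations of noncrossing pair partitions. In that case $\cC(V)$ is the even Temperley--Lieb category $\TL_\delta$. For $\delta^2=m$ this is $\Rep S_m^+$ \cite{Ba}.

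\subsection{Half-braidings and property (T)}

We follow \cite{NY1}. An ind-object is a formal sum $\bigoplus_\gamma\gamma\ot H_\gamma$ over simple objects, where the multiplicity spaces $H_\gamma$ are Hilbert spaces. A \emph{half-braiding} is an ind-object $Z$ with natural unitaries $\sigma_\alpha:\alpha Z\to Z\alpha$ such that $\sigma_{\alpha\beta}=(\sigma_\alpha\ot1)(1\ot\sigma_\beta)$. Bending the two $\alpha$-legs of $\sigma_\alpha$ gives $\sigma_{\bar\alpha}^*$.

For $\fC(V)$, a half-braiding has one ind-object $Z_i$ at each 0-cell, and we usually omit the index. Every half-braiding $Z_0$ for $\cC(V)$ extends to $\fC(V)$. Indeed, one identifies the remaining objects with modules and bimodules over $Q=V\bar V$ and puts $Z_1=Z_0\ot Q$; see \cite{NY1,NY2}.

For $\xi\in\Hom(\one,Z)$ and $b\in\End(Z)$ put
\[
M_\alpha\xi=(\id\ot\tr)\bigl(\sigma_\alpha(1\ot\xi)\bigr),\qquad
\Phi_\alpha(b)=(\id\ot\tr)\bigl(\sigma_\alpha(1\ot b)\sigma_\alpha^*\bigr).
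\]
The maps $M_\alpha$ and $\Phi_\alpha$ are contractions for $\|\cdot\|_2$, and $\Phi_\alpha$ is positive, unital and trace preserving. Both $\alpha\mapsto d(\alpha)M_\alpha$ and $\alpha\mapsto d(\alpha)\Phi_\alpha$ are additive and multiplicative, and they send duals to adjoints.

A tensor category has \emph{property (T)} if, for every half-braiding, the existence of almost invariant unit vectors for the operators $M_\alpha$ implies the existence of a non-zero invariant vector \cite{PV,NY1}.

\section{Harmonic cocycles}\label{sec:cocycles}

Throughout this section $V$ is a generator and all objects belong to $\fC(V)$. We omit tensor factors $1_Z$ from the notation.

\subsection{Existence and first properties}

\begin{definition}
A \emph{cocycle} with values in a half-braiding $Z$ is a natural family of morphisms $X_\alpha:\alpha\to Z\alpha$ such that
\[
X_{\alpha\beta}=X_\alpha\ot1+(\sigma_\alpha\ot1)(1\ot X_\beta).
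\]
\end{definition}

On a product $\alpha_1\cdots\alpha_k$ we thus have $X=X_1+\dots+X_k$, where
\[
X_i=(\sigma_{\alpha_1\cdots\alpha_{i-1}}\ot1)(1\ot X_{\alpha_i}\ot1).
\]
The endomorphisms $c_\alpha=X_\alpha^*X_\alpha$ are natural. For simple $\alpha$ they are scalars, denoted by $c(\alpha)$. Put $X^r_\alpha=\sigma_\alpha^*X_\alpha:\alpha\to\alpha Z$, and let $X^\flat_\alpha:\alpha\bar\alpha\to Z$ be obtained from $X_\alpha$ by bending. Naturality with respect to the cap $\cap:\bar\alpha\alpha\to\one$ gives
\begin{equation}\label{eq:dual}
(\cap\ot1)(1\ot X_\alpha^r)=-X^\flat_{\bar\alpha}.
\end{equation}
In particular $c(\bar\alpha)=c(\alpha)$.

\begin{definition}
A cocycle is \emph{harmonic} if $c(V)=1$, $X_V^\flat e=0$ and $X_{\bar V}^\flat e'=0$.
\end{definition}

The last two conditions say that $X_{V^\pm}$ has vanishing right partial trace. By \eqref{eq:dual}, $X^r_{V^\pm}$ then has vanishing left partial trace.

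\begin{proposition}\label{prop:existence}
If $\cC(V)$ does not have property (T), there is a harmonic cocycle.
\end{proposition}
\begin{proof}
We adapt the argument for groups in \cite{Oz}. Take a half-braiding with almost invariant vectors and no invariant vector, and extend it to $\fC(V)$. Consider the self-adjoint contraction $M=\left(\begin{smallmatrix}0&M_V\\M_{\bar V}&0\end{smallmatrix}\right)$ on $\Hom(\one,Z_0)\oplus\Hom(\one,Z_1)$. A vector $\xi$ of this space defines the cocycle $X_\alpha=\sigma_\alpha(1\ot\xi)-\xi\ot1$. It satisfies $c(V)=\langle(1-M)\xi,\xi\rangle$, and the normalised partial traces of $X_V$ and $X_{\bar V}$ are the two components of $(M-1)\xi$. It follows that $1$ is not an eigenvalue of $M$. It does belong to the spectrum, because it belongs to the spectrum of $M^2$ and the spectrum of $M$ is symmetric.

So there are $t_n\to0$ and vectors $\xi_n$ with spectral support in $[1-2t_n,1-t_n]$ and $\langle(1-M)\xi_n,\xi_n\rangle=1$. Then $\|(1-M)\xi_n\|^2\le2t_n$. The associated cocycles have norm at most $k$ on words of length $k$. Replace each multiplicity space of $Z$ by its ultrapower. The multiplicity spaces of $\alpha Z$ and $Z\alpha$ are finite sums of those of $Z$, so $\sigma$ and the sequence of cocycles pass to the ultrapower. The resulting cocycle is harmonic.
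\end{proof}

For the rest of this section we fix a harmonic cocycle. Its \emph{covariance} is
\[
h_V=(\id\ot\tr)(X_VX_V^*)=\delta^{-1}X_V^\flat X_V^{\flat*}\in\End(Z_0).
\]
It is positive, $\Tr h_V=1$, and its support is isomorphic to a subobject of $V\bar V\ominus\one$. We define $h_{\bar V}$ in the same way. For any object $\alpha$ we put
\[
\Omega_\alpha=\re(X_1^*X_2)=\re\bigl((X_\alpha^{r*}\ot1)(1\ot X_{V^\pm})\bigr)\in\End(\alpha V^\pm).
\]

\begin{lemma}\label{lem:omega}
\begin{enumerate}
\item[(i)] We have $2\Omega_\alpha=c_{\alpha V^\pm}-c_\alpha\ot1-1$ and $\Tr\Omega_\alpha=0$. In particular, $\Omega_\alpha$ is central if $\alpha$ is simple.
\item[(ii)] For $y:\alpha\to\alpha Z$ and $\theta=(y^*\ot1)(1\ot X_{V^\pm})$ we have $\tr(\theta\theta^*)\le\|y\|^2\|h_{V^\pm}\|$. In particular, $\tr\Omega_\alpha^2\le\|c_\alpha\|\,\|h_{V^\pm}\|$.
\item[(iii)] There is a positive $x\in(1-e)P$ with $\tau(x)=1$ and $\Omega_{\bar V}=-\re\hat x$.
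\end{enumerate}
\end{lemma}
\begin{proof}
For (i), expand $(X_1+X_2)^*(X_1+X_2)$ and use that $X_{V^\pm}$ has vanishing partial trace. For (ii), the normalised right partial trace of $\theta\theta^*$ is $y^*(1\ot h_{V^\pm})y$. For (iii), equation \eqref{eq:dual} shows that $-X_1^*X_2\in P'$ is a rotation of $X_V^{\flat*}X_V^\flat$.
\end{proof}

\subsection{Intertwiners as polygons}

Let $S:\alpha_1\cdots\alpha_k\to\beta_1\cdots\beta_l$ be a morphism. We attach the vector $X_iS$ to the leg $\beta_i$ and the vector $-SX_i$ to the leg $\alpha_i$.

\begin{lemma}\label{lem:polygon}
These vectors sum to zero, and their inner products do not change when $S$ is bent. If $S$ is bent into $\tilde S$ so that a set of cyclically consecutive legs forms the target $\gamma$, the sum of their vectors has squared norm $\Tr(c_\gamma\tilde S\tilde S^*)$. If they form the source $\gamma$, it has squared norm $\Tr(c_\gamma\tilde S^*\tilde S)$.
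\end{lemma}
\begin{proof}
The sum vanishes by naturality. Bending the rightmost leg is an isometry on the space containing the vectors, and it maps the vector of each other leg to the corresponding vector of the bent morphism. Since the sums vanish, the same is true for the bent leg. For the leftmost leg, first compose all vectors with $\sigma_{\beta_1\cdots\beta_l}^*$, which moves $Z$ to the right, and then argue in the same way. The two formulas now follow from the naturality of $c$.
\end{proof}

In particular, the vector of a leg $V^\pm$ has norm $\|S\|_2$.

\begin{definition}
A \emph{quadrilateral} is a morphism $S:U\gamma\to\beta U'$ with $U,U'\in\{V,\bar V\}$. Bending $U$ and $U'$ gives its rotation $S':\gamma\bar U'\to\bar U\beta$. Its \emph{energy} is $\cE(S)=\|X_2S-SX_1\|_2^2$.
\end{definition}

So the energy vanishes exactly when the four vectors form a parallelogram.

\begin{lemma}\label{lem:quad}
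Every quadrilateral satisfies
\begin{enumerate}
\item[(i)] $\cE(S)=-2\Tr(\Omega_\beta SS^*)-2\Tr(\Omega_\gamma S'^*S')$,
\item[(ii)] $\cE(S)=\|X_1S^*-S^*X_2\|_2^2=\|X_1S'-S'X_2\|_2^2=\|X_2S'^*-S'^*X_1\|_2^2$,
\item[(iii)] $\|[X_2,|S^*|]\|_2^2\le2\cE(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_U,x_\gamma,x_\beta,x_{U'}$ be the four vectors. They sum to zero and $\|x_U\|_2=\|x_{U'}\|_2$, so
\[
\cE(S)=\|x_U+x_{U'}\|_2^2=2\re\langle x_{U'},x_U+x_{U'}\rangle=-2\re\langle x_{U'},x_\beta\rangle-2\re\langle x_{U'},x_\gamma\rangle.
\]
Polarisation, Lemma \ref{lem:polygon} and Lemma \ref{lem:omega}(i) give (i). The first two quantities in (ii) both equal $2\|S\|_2^2-2\re\Tr(S^*X_2^*SX_1)$. The last two agree for the same reason, and the first and third agree by Lemma \ref{lem:polygon}. For (iii), apply \eqref{eq:lip} with $\varphi=|\cdot|$ to the commutator of $X_1\oplus X_2$ and $\left(\begin{smallmatrix}0&S^*\\S&0\end{smallmatrix}\right)$.
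\end{proof}

\subsection{Finite dimensional cocycles}

\begin{proposition}\label{prop:finite}
Suppose that $q_i\in\End(Z_i)$ are projections of finite trace with $\sigma_V(1\ot q_1)=(q_0\ot1)\sigma_V$, and that the cocycle $qX$ is non-zero. Then $\cC(V)$ has a symmetric subcategory containing a non-trivial simple summand of $V\bar V$.
\end{proposition}
\begin{proof}
The range of $q_0$ is an object of the Drinfeld centre of $\cC(V)$, and $q_0X_V\neq0$. Choose a summand $W$, simple in the centre, in which $X_V$ has a non-zero component. By harmonicity, $W$ contains a non-trivial summand of $V\bar V$. Replace $X$ by its component in $W$. Put $A=V\bar V$. The right partial traces of $X_A$ over $\bar V$ and over $A$ are $X_V$ and $0$. Hence $X_A\ne0$ and the $n$ summands of $X_{A^n}$ are orthogonal, so that $\tr(c_{A^n})=n\tr(c_A)\to\infty$.

Let $s=\sigma_W\in\End(WW)$. Naturality of $\sigma$ with respect to $X_\alpha$ gives
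\[
(1\ot\sigma_\alpha)(X_\alpha\ot1)=(s^*\ot1)(1\ot X_\alpha)\sigma_\alpha .
\]
Naturality of $X$ with respect to $\sigma_\alpha$ gives $(1\ot\sigma_\alpha)X_{\alpha W}=X_{W\alpha}\sigma_\alpha$. Up to two terms of norm at most $\|X_W\|$, this is the displayed equation with $s$ in place of $s^*$. Hence, with $b=s-s^*$,
\[
\|(b\ot1)(1\ot X_\alpha)\|\le2\|X_W\|\qquad\text{for all }\alpha .
\]
The partial trace $(\tr\ot\id)(b^*b)$ is an endomorphism of $W$ in the centre, so it is a scalar $\lambda$. We obtain $\lambda\tr(c_\alpha)\le4\|X_W\|^2$ for all $\alpha$. Therefore $\lambda=0$ and $s^2=1$.

Thus the braiding of the centre is symmetric on tensor products of copies of $W$ and $\bar W$. It is natural in one variable for all morphisms of $\cC(V)$, because it comes from a half-braiding. By symmetry it is natural in the other variable too. So it defines a symmetric braiding on the subcategory of $\cC(V)$ generated by $W$.
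\end{proof}

\section{Expanding generators}\label{sec:expanding}

\subsection{The expansion constant}

\begin{definition}
For a generator $V$ we put
\[
\eps(V)=\max\frac{|\tau(\hat pp')|}{\tau(p)\tau(p')},
\]
where $p\in(1-e)P$ and $p'\in(1-e')P'$ run through the minimal projections.
\end{definition}

We have $\eps(\bar V)=\eps(V)$, and $|\tau(\hat xy)|\le\eps(V)\tau(x)\tau(y)$ for all positive $x\in(1-e)P$ and $y\in(1-e')P'$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
\frac{|\tau(\hat pp')|}{\tau(p)\tau(p')}\le\bigl(\tau(p)\tau(p')\bigr)^{-1/2}.
\end{equation}

For $k:\alpha V\to\alpha'V$ put $k^\circ=k-(\id\ot\tr)(k)\ot1$. For $f:V\beta\to V\beta'$ put $f^\circ=f-1\ot(\tr\ot\id)(f)$.

\begin{lemma}\label{lem:comm}
For all such $k$ and $f$,
\[
\|(k\ot1)(1\ot f)-(1\ot f)(k\ot1)\|_2^2\ge2(1-\eps(V))\,\delta^{-1}\|k^\circ\|_2^2\|f^\circ\|_2^2 .
\]
\end{lemma}
\begin{proof}
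We may assume $k=k^\circ$ and $f=f^\circ$, and by bending also $\alpha=\beta=\one$. Then $k^*k$ and $f^*f$ are scalars, so both products have squared norm $\delta^{-1}\|k\|_2^2\|f\|_2^2$. Bend $k$ and $f$ into $k^\flat:V\bar V\to\alpha'$ and $f^\flat:\bar VV\to\beta'$. The inner product of the two products is the trace pairing of a rotation of $k^{\flat*}k^\flat\in(1-e)P$ with $f^{\flat*}f^\flat\in(1-e')P'$. Its modulus is therefore at most $\eps(V)\delta^{-1}\|k\|_2^2\|f\|_2^2$.
\end{proof}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:expanding}
There is $\eps_0>0$ with the following property. If $V$ is a generator with $\eps(V)\le\eps_0$ and $d(V)\ge1/\eps_0$, then $\cC(V)$ has property (T), or $V$ is free, or $\cC(V)$ is symmetric.
\end{theorem}

We fix a harmonic cocycle and write $\eps=\eps(V)$. In this section, $o(\cdot)$ and $O(\cdot)$ refer to $\eps\to0$ and $\delta\to\infty$, \emph{uniformly in all other data}, and we assume throughout that $\eps$ and $1/\delta$ are small enough. Lemma \ref{lem:comm} with $f=X^r_{V^\pm}$, and with $k=X_{V^\pm}$, gives
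\begin{equation}\label{eq:gap}
\|[X_2,k]\|_2^2\ge2(1-\eps)\|k^\circ\|_2^2,\qquad \|[X_1,f]\|_2^2\ge2(1-\eps)\|f^\circ\|_2^2
\end{equation}
for $k\in\End(\alpha V^\pm)$ and $f\in\End(V^\pm\beta)$.

\begin{lemma}\label{lem:large}
\begin{enumerate}
\item[(i)] On every non-trivial simple summand of $V\bar V$ or $\bar VV$, the value of $\Omega_{V^\pm}$ has modulus at most $\eps$, and the summand has dimension greater than $\delta^2/3$. In particular, $\|h_{V^\pm}\|\le3/\delta^2$.
\item[(ii)] If $\|c_\alpha\|\le16$, then $\Omega_\alpha\le30/\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\alpha$ be simple. Let $p\in\End(\alpha V^\pm)$ be a minimal projection with range $\gamma$, and let $\rho$ be the value of $\Omega_\alpha$ on it. We claim that
\begin{equation}\label{eq:size}
(1+\rho)^2\le c(\gamma)(\tr p+\eps).
\end{equation}
Since $X=X_1+X_2$ commutes with $p$, we have $\re\langle Xp,pX_2p\rangle=(1+\rho)\Tr p$. Hence $(1+\rho)^2\Tr p\le c(\gamma)\|pX_2p\|_2^2$. On the other hand, \eqref{eq:gap} gives
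\[
2\Tr p-2\|pX_2p\|_2^2=\|[X_2,p]\|_2^2\ge2(1-\eps)(1-\tr p)\Tr p .
\]
These two inequalities prove \eqref{eq:size}.

(i) Lemma \ref{lem:omega}(iii), for $V$ and for $\bar V$, gives $|\rho|\le\eps$. Here $c(\gamma)=2(1+\rho)$, so \eqref{eq:size} gives $\tr p\ge(1-3\eps)/2>1/3$.

(ii) We may assume that $\alpha$ is simple and $\rho\ge0$. Then $c(\gamma)\le17+2\rho\le17(1+\rho)^2$, so $\tr p\ge1/18$. Lemma \ref{lem:omega}(ii) gives $\rho^2\tr p\le48/\delta^2$.
\end{proof}

\subsection{From a relation to an almost invariant projection}

\begin{lemma}\label{lem:relation}
If $V$ is not free, there is a non-zero quadrilateral $S:U\gamma\to f_jU'$ such that $j\ge1$, the object $f_j$ is simple, $\|h_U\|_2\ge\|h_{U'}\|_2$, and $\cE(S)=o(\|S\|_2^2)$.
\end{lemma}
\begin{proof}
Let $n\ge2$ be minimal such that a word of length $n$ has an endomorphism $S_0\ne0$ orthogonal to all noncrossing pair partitions. By rotation, such an $S_0$ exists for both words of length $n$. By minimality, the $f_k$ with $k<n$ are simple, and capping two adjacent legs of $S_0$ gives zero. So $S_0$ and its rotations are supported on $f_n$, and $S_0$ is a quadrilateral $Uf_{n-1}\to f_{n-1}U'$. If $n=2$, choose the word for which $\|h_U\|_2\ge\|h_{U'}\|_2$. Then $S=S_0$ is as required, by Lemmas \ref{lem:quad}(i) and \ref{lem:large}(i).

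Let $n\ge3$. Then $\|h_V\|_2=\|h_{\bar V}\|_2=(\delta^2-1)^{-1/2}$. For simple $\alpha$ put $\nu(\alpha)=(\tr\Omega_\alpha^2)^{1/2}$. For $k\le n-2$ and a fixed first letter, let $\rho_k$ be the value of $\Omega_{f_k}$ on $f_{k+1}$. Then $\rho_0=0$. By Lemma \ref{lem:omega}(i), the value of $\Omega_{f_k}$ on $f_{k-1}$ is $-1-\rho_{k-1}$, and
\[
d_{k+1}\rho_k=d_{k-1}(1+\rho_{k-1}).
\]
As $d_{k+1}\ge(\delta-1)d_k$, induction gives $0\le\rho_k\le4/\delta^2$. Consequently $\nu(f_k)=O(1/\delta)$ for $k\le n-2$.

Next, let $\alpha$ and $\gamma$ be simple, and let $s:\gamma\to V^\pm\alpha$ be an isometry. Then $X^r_\gamma=(s^*\ot1)(1\ot X^r_\alpha)s+y$ with $\|y\|\le1$. So
\[
\Omega_\gamma=(s^*\ot1)(1\ot\Omega_\alpha)(s\ot1)+\re\theta,
\]
with $\theta$ as in Lemma \ref{lem:omega}(ii). The left partial trace of $ss^*$ is a scalar, so the square of the first term has normalised trace at most $\nu(\alpha)^2$. Hence $\nu(\gamma)\le\nu(\alpha)+2/\delta$. Applying this twice, we find $\nu=O(1/\delta)$ for $f_{n-1}$ and for each simple summand $\gamma$ of $f_n$.

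Let $\rho$ be the value of $\Omega_{f_{n-1}}$ on such a summand $\gamma$. The value of $\Omega_\gamma$ on $f_{n-1}\subset\gamma V^\pm$ is $-1-\rho$. Therefore
\[
\rho^2\,\frac{d(\gamma)}{\delta d_{n-1}}\le\nu(f_{n-1})^2,\qquad(1+\rho)^2\,\frac{d_{n-1}}{\delta d(\gamma)}\le\nu(\gamma)^2 .
\]
Multiplying these gives $|\rho(1+\rho)|=O(1/\delta)$. So $\rho$ is within $O(1/\delta)$ of $0$ or of $-1$.

If the first case occurs for all $\gamma$ and both words, then $S=S_0$ is as required by Lemma \ref{lem:quad}(i). Otherwise take $\gamma$ with $\rho=-1+O(1/\delta)$, and bend the inclusion $\gamma\to\bar Uf_{n-2}U'$ into a quadrilateral $S:U\gamma\to f_{n-2}U'$. Both $S$ and $S'$ have their range in an object $f_{n-1}$. So Lemma \ref{lem:quad}(i) gives
\[
\cE(S)=2(1+\rho-\rho_{n-2})\|S\|_2^2=o(\|S\|_2^2).\qedhere
\]
\end{proof}

For $b\in\End(Z_0)$ and $\alpha\in\cC(V)$ put $\partial_\alpha b=\sigma_\alpha(1\ot b)\sigma_\alpha^*-b\ot1$. If $b$ is self-adjoint and has support of finite trace, then
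\begin{equation}\label{eq:partial}
\|\partial_{V\bar V}b\|_2^2=2\delta^2\bigl(\|b\|_2^2-\|\Phi_{\bar V}b\|_2^2\bigr).
\end{equation}

\begin{lemma}\label{lem:almost}
Suppose that $V$ is not free. After exchanging $V$ and $\bar V$ if necessary, there is a $2\delta^2$-Lipschitz function $\varphi$ with $\varphi(0)=0$ such that $q_0=\varphi(h_V)$ is a non-zero projection and
\[
\kappa:=\Tr q_0-\|\Phi_{\bar V}q_0\|_2^2=o(\delta^2).
\]
\end{lemma}
\begin{proof}
Take $S$ from Lemma \ref{lem:relation}, normalised by $\tr(SS^*)=1$. We may assume $U=V$, and we write $h=h_V$. By Lemma \ref{lem:quad}(iii) and \eqref{eq:gap}, we have $\||S^*|^\circ\|_2=o(\|S\|_2)$. Since $f_j$ is simple, the partial trace of $|S^*|$ is a scalar. It follows that $\tr|SS^*-1|=o(1)$.

For a morphism $x$ with target $Zf_jU'$ put $\cov(x)=(\id\ot\tr_{f_jU'})(xx^*)$. The partial trace of $S^*S$ over $\gamma$ is a scalar, so $\cov(SX_1)=h$. Moreover $\cov(X_2)=\Phi_{f_j}(h_{U'})$. In trace norm, the difference $\cov(SX_1)-\cov(X_2S)$ is $o(1)$ by the energy bound and the Cauchy--Schwarz inequality. The difference $\cov(X_2S)-\cov(X_2)$ is at most $\tr|SS^*-1|$. Hence
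\[
\Tr|h-\Phi_{f_j}(h_{U'})|=o(1).
\]
We have $\|h\|\le3/\delta^2$ and $\|h\|_2^2\ge1/\delta^2$, so
\begin{equation}\label{eq:corr}
\langle h,\Phi_{f_j}h_{U'}\rangle=(1+o(1))\|h\|_2^2 .
\end{equation}

Consider the self-adjoint contraction $\Phi=\left(\begin{smallmatrix}0&\Phi_V\\\Phi_{\bar V}&0\end{smallmatrix}\right)$. The map $\Phi_{f_j}$ is a block of $g_j(\Phi)$, where $g_j(t)$ is the $j$-th Chebyshev polynomial at $\delta t$, divided by $d_j$. Pairing opposite roots shows that $|g_j(t)|\le|t|^j$ for $2/\delta\le|t|\le1$. For $|t|\le2/\delta$ we have $|g_j(t)|\le g_j(2/\delta)$. Thus $g_j(t)^2\le t^2+4/\delta^2$ on $[-1,1]$ for every $j\ge1$. Together with \eqref{eq:corr} and $\|h_{U'}\|_2\le\|h\|_2$, this gives
\[
\|h\|_2^2-\|\Phi_{\bar V}h\|_2^2=o(\delta^{-2}).
\]

By Lemma \ref{lem:large}(i), $h$ has at most two non-zero eigenvalues. The largest one is at least $1/\delta^2$. So between $0$ and $\|h\|$ the spectrum has a gap of length at least $1/(2\delta^2)$. Let $\varphi$ be $0$ below this gap, $1$ above it, and affine on it. By \eqref{eq:lip} and \eqref{eq:partial}, $\kappa\le4\delta^4\cdot o(\delta^{-2})$.
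\end{proof}

\subsection{From almost invariance to invariance}

We now apply Lemma \ref{lem:quad} to a compression of the half-braiding itself. Since $\Tr\Omega_\alpha$ vanishes exactly, every error term is proportional to $\kappa$.

\begin{lemma}\label{lem:exact}
In Lemma \ref{lem:almost} we have $\kappa=0$, and there is a projection $q_1$ of finite trace with $\sigma_V(1\ot q_1)=(q_0\ot1)\sigma_V$.
\end{lemma}
\begin{proof}
Put $h=h_V$ and $g=\Phi_{\bar V}q_0$. Then $0\le g\le1$ and $\kappa=\Tr(g-g^2)$. Let $q_1$ be the spectral projection of $g$ for $[1/2,1]$, and let $W_i$ be the range of $q_i$. The object $W_0$ embeds in $V\bar V\ominus\one$. Each simple summand of $W_1$ occurs in $\bar VW_0V$, and hence in a word of length $4$. So $\|c_{W_i}\|\le16$. Consider the quadrilateral
\[
T=(q_0\ot1)\sigma_V(1\ot q_1):VW_1\to W_0V .
\]
Its rotation $T'$ is a compression of $\sigma_{\bar V}^*$, so both $T$ and $T'$ are contractions.

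\emph{Step 1: the energy of $T$.} We have $\|T\|_2^2=\|T'\|_2^2=\delta\Tr(gq_1)$. Therefore
\begin{equation}\label{eq:defect}
\Tr(1-TT^*)+\Tr(1-T'^*T')=\delta\Tr\bigl(g(1-q_1)+(1-g)q_1\bigr)\le2\delta\kappa .
\end{equation}
By Lemmas \ref{lem:quad}(i), \ref{lem:omega}(i) and \ref{lem:large}(ii),
\[
\cE(T)=2\Tr\bigl(\Omega_{W_0}(1-TT^*)\bigr)+2\Tr\bigl(\Omega_{W_1}(1-T'^*T')\bigr)\le120\kappa .
\]

\emph{Step 2: $T$ and $T'$ are almost coisometries.} Lemma \ref{lem:quad}(ii) gives $\|[X_2,TT^*]\|_2^2\le4\cE(T)$. So $\|(TT^*)^\circ\|_2^2=O(\kappa)$ by \eqref{eq:gap}. The positive morphism $b=(\id\ot\tr)(1-TT^*)\in\End(W_0)$ has trace at most $2\kappa$ by \eqref{eq:defect}. By Lemma \ref{lem:large}(i), its norm is at most $6\kappa/\delta^2=o(1)$. Thus $\|b\ot1\|_2^2=o(\delta)\kappa$. The same reasoning, with $X_1$ and the left partial trace, applies to $T'T'^*\in\End(\bar VW_0)$, because $\Tr(1-T'T'^*)=\Tr(1-TT^*)$. We obtain
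\begin{equation}\label{eq:coiso}
\|1-TT^*\|_2^2+\|1-T'T'^*\|_2^2=o(\delta)\kappa .
\end{equation}

\emph{Step 3: an upper bound for $\partial_{W_0}q_0$.} Bending the outgoing leg $V$ of $X_2T$ and of $TX_1$ gives two morphisms $VW_1\bar V\to Z_0W_0$, namely
\[
A=\sigma_{W_0}(1\ot X_V^\flat)(T\ot1),\qquad B=(X_V^\flat\ot1)(1\ot T').
\]
We have $\|A-B\|_2^2=\cE(T)$, and $\|A\|^2,\|B\|^2\le\|X^\flat_V\|^2=\delta\|h\|\le3/\delta$. Hence $\|AA^*-BB^*\|_2^2=O(\kappa/\delta)$. By \eqref{eq:coiso},
\[
\|AA^*-\delta\,\sigma_{W_0}(1\ot h)\sigma_{W_0}^*\|_2^2\le(3/\delta)^2\,\delta\,\|1-TT^*\|_2^2=o(1)\kappa,
\]
and likewise $\|BB^*-\delta\,h\ot1\|_2^2=o(1)\kappa$. So $\delta^2\|\partial_{W_0}h\|_2^2=o(1)\kappa$. Since $q_0=\varphi(h)$, inequality \eqref{eq:lip} gives
\begin{equation}\label{eq:upper}
\|\partial_{W_0}q_0\|_2^2=o(\delta^2)\kappa .
\end{equation}

\emph{Step 4: a lower bound.} Let $k:V\to W_0V$ be obtained by bending a coisometry $V\bar V\to W_0$. Then $k=k^\circ$ and $(\id\ot\Tr)(kk^*)=1$, so $\|k\|_2^2=d(W_0)$. The projection $f=\sigma_V^*(q_0\ot1)\sigma_V$ has normalised left partial trace $g$, so $\|f^\circ\|_2^2=\delta\kappa$. By naturality of $\sigma$,
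\[
\sigma_{W_0V}\bigl((1\ot f)(k\ot1)-(k\ot1)f\bigr)\sigma_V^*=(\partial_{W_0}q_0\ot1)(1\ot k).
\]
The right hand side has the same $2$-norm as $\partial_{W_0}q_0$. Lemmas \ref{lem:comm} and \ref{lem:large}(i) now give
\[
\|\partial_{W_0}q_0\|_2^2\ge2(1-\eps)\,d(W_0)\,\kappa\ge\delta^2\kappa/2 .
\]
Comparing with \eqref{eq:upper}, we find $\kappa=0$. Then $g=q_1$ and $f^\circ=0$, which means $f=1\ot q_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expanding}]
Suppose that $\cC(V)$ does not have property (T) and that $V$ is not free. Proposition \ref{prop:existence} and Lemma \ref{lem:exact} provide the hypothesis of Proposition \ref{prop:finite}, which is unchanged when $V$ and $\bar V$ are exchanged. We obtain a symmetric subcategory of $\cC(V)$, and the part of $V\bar V$ lying in it is a sub-Q-system different from $\one$. If this sub-Q-system were proper, we would have $V\cong V_1V_2$ with $d(V_i)>1$. There would then be a non-zero $k=k^\circ$ acting only on $V_1$ and a non-zero $f=f^\circ$ acting only on $V_2$. They commute, which contradicts Lemma \ref{lem:comm}. So the symmetric subcategory is all of $\cC(V)$.
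\end{proof}

\section{Stability of Q-systems}\label{sec:stability}

Let $Y$ be an object of a tensor category with $\Hom(\one,Y)=0$ and $d=d(Y)>1$. Assume that $Y$ carries a standard self-duality $\cup:\one\to YY$ that is invariant under rotation. Morphisms between powers of $Y$ can then be drawn with unoriented strings. We identify morphisms that differ by bending, and we denote the rotation by one leg by $R$.

\begin{definition}
A \emph{vertex} on $Y$ is a rotation invariant morphism $m:YY\to Y$ such that $m^*$ is obtained from $m$ by bending. We put
\[
z=mm^*,\qquad I=m^*m,\qquad H=RI=(m\ot1)(1\ot m^*),\qquad E=\cup\cup^*,\qquad\lambda=\frac{\tr z}{d-1}.
\]
The \emph{defect} of $m$ is $\Delta=I-H+\lambda(E-1)\in\End(YY)$.
\end{definition}

The vertices form a finite dimensional real vector space. The defect satisfies $\Delta^*=\Delta=-R\Delta$. Capping two adjacent legs of $\Delta$ gives $-w$, where $w=z-\tr z$. In particular, $\Delta$ is orthogonal to $E$ and to $1$.

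If $m\ne0$ and $\Delta=0$, then $\one\oplus Y$ is a Q-system. Indeed, let $\one$ be the unit and define the product on $YY$ by $\cup^*\oplus\lambda^{-1/2}m$. The $Y$-component of the associativity law is $\Delta=0$, and its $\one$-component is the rotation invariance of $m$. The product is rotation invariant and its adjoint is obtained by bending, so the Frobenius relation is a rotation of the associativity law.

\begin{proposition}\label{prop:stability}
Consider a sequence of pairs $(Y,m)$ with $d\to\infty$, such that all simple summands of $Y$ have dimension at least $d/C$ for a constant $C$. Assume that
\begin{equation}\label{eq:approx}
\|z-1\|=o(1),\qquad\|\Delta\|=o(1),\qquad\|\Delta\|_2=o(\sqrt d).
\end{equation}
Then $\one\oplus Y$ is a Q-system for all but finitely many terms of the sequence.
\end{proposition}
\begin{proof}
Call the given vertices $m_0$. Choose $\eta\to0$ with $\|\Delta(m_0)\|_2/\eta=o(\sqrt d)$, and let $m$ be a vertex that minimises $\|\Delta(m)\|_2+\eta\|m-m_0\|_2$. Then $\|m-m_0\|_2=o(\sqrt d)$, so $\|m-m_0\|=o(1)$ by \eqref{eq:op}. Hence $m$ also satisfies \eqref{eq:approx}. We show that its defect vanishes eventually. Suppose that this fails, and pass to a subsequence on which $\Delta\ne0$.

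\emph{Step 1: the gradient.} Put $u=m\Delta=zm-mH-\lambda m$. Write $w_i$ for $w$ acting on the $i$-th leg, the output of $m$ being leg $1$. The triangle $mH$ is a vertex, so $u-w_1m$ is a vertex. Therefore the average $g$ of the three rotations of $u$ is a vertex, and
\begin{equation}\label{eq:u}
u=g+\tfrac13(2w_1-w_2-w_3)m .
\end{equation}
Since $R\Delta=-\Delta$ and $\Delta\perp E-1$, the derivative of $\|\Delta\|_2^2$ in the direction of a vertex $s$ is
\[
4\Tr\bigl(\Delta(s^*m+m^*s)\bigr)=8\re\langle u,s\rangle=8\re\langle g,s\rangle .
\]
The choice of $m$ thus gives $\|g\|_2\le\eta\|\Delta\|_2=o(\|\Delta\|_2)$.

\emph{Step 2: $w$ and $u$ are small.} The vector $\omega=(w\ot1)\cup$ is killed by $I$ and $E$, so $H\omega=-(\Delta+\lambda)\omega$. For $i\ne j$ it follows that
\[
\langle w_im,w_jm\rangle=\langle H\omega,\omega\rangle=o(\|w\|_2^2),\qquad\|w_im\|_2^2=\Tr(w^2z)=(1+o(1))\|w\|_2^2 .
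\]
By \eqref{eq:u}, the number $a=\re\langle(w_2+w_3)m,u\rangle$ therefore satisfies
\[
a=-\bigl(\tfrac23+o(1)\bigr)\|w\|_2^2+O(\|w\|_2\|g\|_2).
\]
Now let $\Sigma=w_1+w_2+w_3+w_4$ act on morphisms with four legs. It commutes with $R$. We have $\langle\Sigma I,\Delta\rangle=2a$ and $\langle\Sigma E,\Delta\rangle=-4\|w\|_2^2$. As $\Delta=(1-R)(I+\lambda E)$, this gives
\[
4a-8\lambda\|w\|_2^2=\langle\Sigma\Delta,\Delta\rangle=o(\|\Delta\|_2^2),
\]
where the last step uses $\|w\|=o(1)$. Comparing the two expressions for $a$, we obtain $\|w\|_2=o(\|\Delta\|_2)$. By \eqref{eq:u}, also $\|u\|_2=o(\|\Delta\|_2)$.

\emph{Step 3: the pentagon.} View $\Delta$ in $\Hom(\one,Y^4)$ and put $v=(m^*\ot1\ot1\ot1)\Delta\in\Hom(\one,Y^5)$. The terms of $v$ coming from $I$ and $H$ are rotations of each other, and so are those coming from $E$ and $1$. Hence $\sum_{j=0}^4R^jv=0$, and
\[
\|v\|_2^2\le2|\langle Rv,v\rangle|+2|\langle R^2v,v\rangle| .
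\]
On the left, $\|v\|_2^2=\Tr(\Delta(z\ot1)\Delta)=(1+o(1))\|\Delta\|_2^2$. In $\langle R^2v,v\rangle$ the two copies of $m$ sit on disjoint pairs of legs, so up to sign this is an inner product of two rotations of $u$. Its modulus is at most $\|u\|_2^2$. In $\langle Rv,v\rangle$ they share one leg and form $H$, so up to sign this number is
\[
\Tr(\Delta H\Delta)=\|u\|_2^2+\lambda\|w\|_2^2-\lambda\|\Delta\|_2^2-\Tr\Delta^3=o(\|\Delta\|_2^2).
\]
We conclude that $\|\Delta\|_2^2=o(\|\Delta\|_2^2)$, a contradiction.
\end{proof}

\section{Objects of minimal dimension}\label{sec:minimal}

For a non-trivial tensor category $\cC$, let $N(\cC)$ be the infimum of the dimensions of its non-trivial simple objects. In this section we prove the following.

\begin{proposition}\label{prop:minimal}
Consider a sequence of tensor categories $\cC$ with $N=N(\cC)\to\infty$, and non-trivial simple objects $V\in\cC$ with $\delta=d(V)\le N+1$. Assume that no $\cC(V)$ has property (T) and that $\inf\eps(V)>0$. Then, along a subsequence, there are Q-systems $Q\ne\one$ in $\cC$ with $d(Q)=O(N)$.
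\end{proposition}

We omit the index of the sequence and take all limits along a fixed free ultrafilter. On $P$ and $P'$ put $|x|_1=\tau(|x|)$ and $|x|_2=\tau(x^*x)^{1/2}$. Every minimal projection other than $e$ and $e'$ satisfies $\tau(p)\ge N/\delta=1-o(1)$, whereas $\tau(e)=\tau(e')=o(1)$.

\subsection{The limit algebra}

\begin{definition}
A sequence $x$ in $P$ or $P'$ is \emph{tame} if $\|x\|$ and $|x|_1$ are bounded. Let $\cK$ be the $*$-algebra of tame sequences in $P$, modulo those with $|x|_2\to0$. Let $\cL\subset\cK$ consist of the classes of sequences $x$ for which both $x$ and $\hat x$ are tame.
\end{definition}

A tame sequence is zero in $\cK$ if and only if $\|(1-e)x\|\to0$. So $\cK$ is a $*$-subalgebra of the C$^*$-ultraproduct of the algebras $(1-e)P$, and we use the order inherited from it. The same holds for $P'$.

By \eqref{eq:op} and \eqref{eq:fourier}, the Fourier transform of a tame sequence is bounded in norm, and the convolution of two tame sequences is tame. As $|x*y|_2=|\hat x\hat y|_2$, convolution is well defined on $\cK$. Moreover $\hat x\hat y$ is tame if $x$ and $y$ are, so
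\[
\cK*\cK\subset\cL .
\]
The Fourier transform also turns products into convolutions. Hence $\cL$ is a $*$-subalgebra of $\cK$, and it is invariant under $x\mapsto\bar x$. For a non-zero projection $k\in\cL$ we have
\begin{equation}\label{eq:nonzero}
k*\bar k\ne0,
\end{equation}
because the Fourier transform of this element is $\hat k\hat k^*$, with $\hat k$ tame and non-zero.

\begin{definition}
A projection $r\in\cL$ is \emph{closed} if $r=\bar r\ne0$ and $r*r\in r\cK r$.
\end{definition}

\begin{lemma}\label{lem:closed}
There is a closed projection.
\end{lemma}
\begin{proof}
Let $p$ and $p'$ realise $\eps(V)$. By \eqref{eq:cs}, both are tame. We have
\[
\tau(\hat p^*\hat pp')\ge|\tau(\hat pp')|^2/\tau(p')=\eps(V)^2\tau(p)^2\tau(p'),
\]
so $|\hat p^*\hat p|_2$ is bounded below. Thus $\bar p*p$ is a non-zero element of $\cL$.

Choose harmonic cocycles by Proposition \ref{prop:existence}. Let $c_0$ be the limit of the least value of $c$ on the non-trivial simple summands of $\bar VV$.

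\emph{Case 1: $c_0>0$.} Let $S\in P$ be tame, regard it as a quadrilateral, and put $k=|S^*|$. The commutator $[X_2,k]$ is the sum of the vectors of the two right legs of $k$. By Lemma \ref{lem:polygon} and \eqref{eq:fourier}, its squared $2$-norm is at least $(c_0-o(1))(\|k\|_2^2-\tau(k)^2)$. Dividing by $\delta$ and using Lemma \ref{lem:quad}(i) and (iii), we get
\begin{equation}\label{eq:compact}
c_0|S|_2^2\le-4\tau(\Omega_VSS^*)-4\tau(\Omega_{\bar V}S'^*S')+o(1).
\end{equation}
By Lemma \ref{lem:omega}(ii), $\tau(\Omega_{V^\pm}^2)\le\delta/N$. Let $y\in P$ and $y'\in P'$ be the central projections on which $|\Omega_{V^\pm}|\ge c_0/16$. Then $\tau(y)$ and $\tau(y')$ are bounded, so $yP$ and $y'P'$ have bounded dimension. If $|yS|_2\to0$ and $|y'S'|_2\to0$, then \eqref{eq:compact} gives $c_0|S|_2^2\le\frac{c_0}2|S|_2^2+o(1)$, so that $S=0$ in $\cK$. Hence $\cK$ is finite dimensional. So $\cL$ is a non-zero finite dimensional C$^*$-algebra, and its unit is closed.

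\emph{Case 2: $c_0=0$.} There are minimal projections $p'\in(1-e')P'$ on which $\Omega_{\bar V}=-1+o(1)$. The element $x$ of Lemma \ref{lem:omega}(iii) is positive, $\tau(x)=1$ and $\|x\|\le\delta/N$. So it is tame and $|x|_2^2\le1+o(1)$. We have
\[
|\hat x-p'|_2^2=|x|_2^2-(1-o(1))\tau(p').
\]
As $\tau(p')\ge1-o(1)$, it follows that $|x|_2\to1$ and $|\hat x-p'|_2\to0$. The first fact shows that $x$ is a non-zero projection in $\cK$. The second shows that $\bar x=x=x*x$. So $x$ is closed.
\end{proof}

By functional calculus, a closed projection $r$ is represented by projections $r=\bar r\in(1-e)P$ with $\tau(r)$ bounded. Let $Y\subset V\bar V$ be their ranges. Then $d(Y)=O(N)$, so $Y$ has a bounded number of simple summands. In particular $r\cK r$, which is the ultraproduct of the algebras $\End(Y)$, is finite dimensional. We may therefore fix a \emph{minimal} closed projection $r$.

\subsection{An approximate Q-system}

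The canonical self-duality of $V\bar V$ restricts to $Y$, and $m=r\mu(r\ot r)$ is a vertex on $Y$. Here $z=r(r*r)r$, so $\|m\|$ is bounded. The morphism $(r\ot r)\mu^*\mu(r\ot r)$ is rotation invariant. It differs from $I$ by $b^*b$, where $b=(1-r)\mu(r\ot r)$. Since $r$ is closed,
\[
\|b^*b\|_2=\|bb^*\|_2=\|(1-r)(r*r)(1-r)\|_2=o(\sqrt\delta).
\]
Therefore
\begin{equation}\label{eq:IH}
\|I-H\|_2=o(\sqrt\delta).
\end{equation}

\begin{lemma}\label{lem:connected}
There is $\theta>0$ such that $x*r=\theta\,\frac{\tau(x)}{\tau(r)}\,r$ for all $x\in r\cK r$.
\end{lemma}
\begin{proof}
In $\cK$ we have $z=r*r$, which is non-zero by \eqref{eq:nonzero}. Let $\theta$ be its largest eigenvalue, and let $y=\bar y\in\cL$ be the corresponding spectral projection. Using \eqref{eq:IH} twice, we have up to errors $o(\sqrt\delta)$ in $2$-norm
\[
zm=mI\approx m(m\ot1)(1\ot m^*)\approx m(1\ot m)(1\ot m^*)=m(1\ot z).
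\]
As $y$ is a polynomial in $z$, also $ym\approx m(1\ot y)$. Multiplying by $m^*$ gives $r*y=\theta y$ in $\cK$; here we use $0\le r*y\le r*r\in r\cK r$. So $y*y\le\theta y$, and $y$ is closed. By minimality $y=r$, that is, $r*r=\theta r$.

Consequently $\Psi(x)=\theta^{-1}x*r$ is a unital, completely positive, trace preserving and idempotent map on $r\cK r$. Its range is therefore a $*$-subalgebra. Let $k$ be a non-zero projection in the range. Then $k\in\cK*\cK\subset\cL$, and $a=k*\bar k$ is positive and non-zero. It satisfies
\[
\bar a=a,\qquad a\le k*r=\theta k,\qquad a*a\le k*r*r*\bar k=\theta^2a .
\]
Hence the support of $a$ is a closed projection below $k$. By minimality $k=r$. So the range of $\Psi$ consists of the scalar multiples of $r$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minimal}]
Replace $m$ by $\theta^{-1/2}m$. We check \eqref{eq:approx}. Lemma \ref{lem:connected} gives $\|z-1\|=o(1)$. Since $\|\lambda(E-1)\|_2=O(1)$, equation \eqref{eq:IH} gives $\|\Delta\|_2=o(\sqrt N)$. On the non-trivial isotypic components of $YY$, the norm of $\Delta$ is then $o(1)$ by \eqref{eq:op}. On $\Hom(\one,YY)\cong\End(Y)$, the defect acts by
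\[
x\longmapsto-m(x\ot1)m^*+\lambda\Tr(x)1-\lambda x .
\]
By Lemma \ref{lem:connected}, this map tends to zero on every bounded sequence. The operator norm and the normalised $2$-norm on $\End(Y)$ are uniformly equivalent, so $\|\Delta\|=o(1)$. Passing from the ultrafilter to a subsequence, Proposition \ref{prop:stability} shows that $Q=\one\oplus Y$ is a Q-system.
\end{proof}

\section{Classification results}

\subsection{Tensor categories}

\begin{theorem}\label{thm:trichotomy}
There is a constant $N_0$ such that every non-trivial tensor category $\cC$ with $N(\cC)\ge N_0$ has a non-trivial subcategory that has property (T), is equivalent to $\TL_\delta$ for some $\delta>2$, or is symmetric.
\end{theorem}
\begin{proof}
Otherwise there is a sequence of categories $\cC$ without such a subcategory and with $N=N(\cC)\to\infty$. Choose non-trivial simple objects $V\in\cC$ with $d(V)\le N+1$. The subcategories $\cC(V)$ are non-trivial, so they do not have property (T), and Theorem \ref{thm:expanding} shows that eventually $\eps(V)>\eps_0$. By Proposition \ref{prop:minimal}, along a subsequence there are Q-systems $Q\ne\one$ in $\cC$ with $d(Q)=O(N)$. Replacing $Q$ by a sub-Q-system, we may assume that it has no sub-Q-systems except $\one$ and itself.

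Write $Q=U\bar U$ for a generator $U$. Then $N\le d(U)^2=O(N)$, and $\bar UU$ has no sub-Q-systems except $\one$ and itself either. Moreover $\dim\End(\bar UU)=\dim\End(Q)$ is bounded by a constant $L$, because $Q$ has boundedly many simple summands.

Let $A$ be a non-trivial simple subobject of $\bar UU$, and let $B$ be the subobject spanned by $\one$, $A$ and the dual of $A$. The images of the powers of $B$ under multiplication form an increasing chain of subobjects. It becomes stationary after at most $L$ steps, at a sub-Q-system, which must be $\bar UU$. Thus
\[
(1+2d(A))^L\ge d(U)^2\ge N .
\]
So the least dimension $D$ of such an $A$ tends to infinity. By \eqref{eq:cs},
\[
\eps(U)\le\frac{d(U)}{\sqrt{ND}}\longrightarrow0 .
\]
Theorem \ref{thm:expanding} now applies to $U$, and $\cC(U)\subset\cC$ is a subcategory of one of the three kinds. This is a contradiction.
\end{proof}

From now on we fix such an integer $N_0>248$.

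\subsection{Simple compact quantum groups}

\begin{theorem}\label{thm:simple}
Let $\cC$ be a non-trivial tensor category without proper non-trivial subcategories and with $N(\cC)\ge N_0$. Then exactly one of the following holds.
\begin{enumerate}
\item $\cC$ has property (T).
\item $\cC\simeq\TL_\delta$ for some $\delta>2$.
\item $\cC\simeq\Rep K$, where $K$ is one of the groups $PU_m$, $PSO_m$, $PSp_m$.
\end{enumerate}
If $\cC=\Rep G$ for a compact quantum group $G$, then in case 2 we have $G\cong\Aut^+(B,\psi)$ for a finite dimensional C$^*$-algebra $B$ with a $\delta$-form $\psi$.
\end{theorem}
\begin{proof}
The subcategory given by Theorem \ref{thm:trichotomy} is $\cC$ itself. If it is symmetric, then $\cC\simeq\Rep K$ for a compact group $K$ without proper non-trivial closed normal subgroups. If $K$ is finite, we are in case 1. Otherwise $K$ is a connected simple Lie group with trivial centre. Its adjoint representation has dimension greater than $248$, so $K$ is of classical type.

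The categories in cases 2 and 3 have infinitely many simple objects and the Haagerup property \cite{DFY,PV}, so they do not have property (T). Cases 2 and 3 are distinguished by their fusion rules. The last assertion is the classification of the compact quantum groups with representation category $\TL_\delta$; see \cite{DV,Mr}.
\end{proof}

In particular, such a category has either property (T) or the Haagerup property.

\begin{corollary}\label{cor:kac}
Let $G$ be a simple compact quantum group of Kac type that satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] $G$ contains a compact Lie group of dimension at least $N_0^2$.
\item[(b)] $G$ contains the dual of a discrete group that does not have property (T) and cannot be generated by fewer than $N_0$ elements.
\item[(c)] $G$ contains the alternating group $A_n$ for some $n>N_0$, and its discrete dual does not have property (T).
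\end{enumerate}
Then $G$ is monoidally equivalent to $S_m^+$, $PU_m$, $PSO_m$ or $PSp_m$ for some $m$.
\end{corollary}
\begin{proof}
A non-trivial irreducible representation of $G$, of dimension $k$ say, is faithful on every quantum subgroup. So each classical subgroup embeds in $U_k$, and each discrete group whose dual lies in $G$ is generated by $k$ elements. In all three cases it follows that $k\ge N_0$.

In the Kac case, property (T) for $\Rep G$ is equivalent to property (T) for the discrete dual of $G$ \cite{Ar,PV}. The latter passes to the duals of quantum subgroups, and it fails for the dual of an infinite compact group. So case 1 of Theorem \ref{thm:simple} does not occur. In case 2 the Kac condition makes $m=\delta^2$ an integer, and $\TL_\delta\simeq\Rep S_m^+$.
\end{proof}

\begin{remark}
The least dimension of a non-trivial irreducible representation tends to infinity with $m$ in each of the four families. Hence, for each $n$, the simple quantum subgroups of $U_n^+$ that fail property (T) and do not embed in $U_{N_0}^+$ fall into finitely many monoidal equivalence classes. This contrasts with the uncountable family of \cite{RW1}.
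\end{remark}

\begin{remark}
We know of no counterexample to Theorem \ref{thm:simple} in small dimension, once the exceptional Lie groups are added to case 3. Our proof uses large dimension in all of Sections \ref{sec:expanding}--\ref{sec:minimal}, and we leave it as a question whether this hypothesis can be removed.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Ar} Y. Arano, Unitary spherical representations of Drinfeld doubles, \emph{J. Reine Angew. Math.} 742 (2018).

\bibitem{Ba} T. Banica, Symmetries of a generic coaction, \emph{Math. Ann.} 314 (1999).

\bibitem{BS} T. Banica and R. Speicher, Liberation of orthogonal Lie groups, \emph{Adv. Math.} 222 (2009).

\bibitem{Bi} D. Bisch, A note on intermediate subfactors, \emph{Pacific J. Math.} 163 (1994).

\bibitem{BJ} D. Bisch and V. F. R. Jones, Singly generated planar algebras of small dimension, \emph{Duke Math. J.} 101 (2000).

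\bibitem{DFY} K. De Commer, A. Freslon and M. Yamashita, CCAP for universal discrete quantum groups, \emph{Comm. Math. Phys.} 331 (2014).

\bibitem{DV} A. De Rijdt and N. Vander Vennet, Actions of monoidally equivalent compact quantum groups and applications to probabilistic boundaries, \emph{Ann. Inst. Fourier} 60 (2010).

\bibitem{DR} S. Doplicher and J. E. Roberts, A new duality theory for compact groups, \emph{Invent. Math.} 98 (1989).

\bibitem{En} P. Enflo, On the nonexistence of uniform homeomorphisms between $L_p$-spaces, \emph{Ark. Mat.} 8 (1969).

\bibitem{Go} W. T. Gowers, Quasirandom groups, \emph{Combin. Probab. Comput.} 17 (2008).

\bibitem{Hr} E. Hrushovski, Stable group theory and approximate subgroups, \emph{J. Amer. Math. Soc.} 25 (2012).

\bibitem{JLW} C. Jiang, Z. Liu and J. Wu, Noncommutative uncertainty principles, \emph{J. Funct. Anal.} 270 (2016).

\bibitem{Jo} B. E. Johnson, Perturbations of Banach algebras, \emph{Proc. London Math. Soc.} 34 (1977).

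\bibitem{Ka} N. M. Katz, Larsen's alternative, moments, and the monodromy of Lefschetz pencils, in \emph{Contributions to Automorphic Forms, Geometry, and Number Theory}, Johns Hopkins Univ. Press, 2004.

\bibitem{KW} D. Kazhdan and H. Wenzl, Reconstructing monoidal categories, \emph{Adv. Soviet Math.} 16 (1993).

\bibitem{Ki} A. Kitaev, Almost-idempotent quantum channels and approximate C$^*$-algebras, arXiv:2405.02434.

\bibitem{LR} R. Longo and J. E. Roberts, A theory of dimension, \emph{K-Theory} 11 (1997).

\bibitem{MPS} S. Morrison, E. Peters and N. Snyder, Categories generated by a trivalent vertex, \emph{Selecta Math.} 23 (2017).

\bibitem{Mr} C. Mrozinski, Quantum automorphism groups and $SO(3)$-deformations, \emph{J. Pure Appl. Algebra} 219 (2015).

\bibitem{Mu} M. M\"uger, From subfactors to categories and topology I, \emph{J. Pure Appl. Algebra} 180 (2003).

\bibitem{NY1} S. Neshveyev and M. Yamashita, Drinfeld center and representation theory for monoidal categories, \emph{Comm. Math. Phys.} 345 (2016); arXiv:1501.07390.

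\bibitem{NY2} S. Neshveyev and M. Yamashita, A few remarks on the tube algebra of a monoidal category, \emph{Proc. Edinb. Math. Soc.} 61 (2018); arXiv:1511.06332.

\bibitem{Oz} N. Ozawa, A functional analysis proof of Gromov's polynomial growth theorem, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

\bibitem{PSV} S. Popa, D. Shlyakhtenko and S. Vaes, Cohomology and $L^2$-Betti numbers for subfactors and quasi-regular inclusions, \emph{Int. Math. Res. Not.} (2018).

\bibitem{PV} S. Popa and S. Vaes, Representation theory for subfactors, $\lambda$-lattices and C$^*$-tensor categories, \emph{Comm. Math. Phys.} 340 (2015).

\bibitem{RW1} S. Raum and M. Weber, A connection between easy quantum groups, varieties of groups and reflection groups, arXiv preprint, December 2012.

\bibitem{RW2} S. Raum and M. Weber, The full classification of orthogonal easy quantum groups, \emph{Comm. Math. Phys.} 341 (2016).

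\bibitem{Sh} Y. Shalom, Rigidity of commensurators and irreducible lattices, \emph{Invent. Math.} 141 (2000).

\bibitem{Wa1} S. Wang, Quantum symmetry groups of finite spaces, \emph{Comm. Math. Phys.} 195 (1998).

\bibitem{Wa2} S. Wang, Simple compact quantum groups I, \emph{J. Funct. Anal.} 256 (2009); arXiv:0810.5734.

\bibitem{Wa3} S. Wang, On the problem of classifying simple compact quantum groups, arXiv:1303.1842.

\bibitem{Wo} S. L. Woronowicz, Tannaka--Krein duality for compact matrix pseudogroups. Twisted $SU(N)$ groups, \emph{Invent. Math.} 93 (1988).

\end{thebibliography}

\end{document}
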